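# Fleming–Viot particles in Lipschitz domains: large populations survive, but a fixed population need not

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $D\subset\mathbb R^d$ be open, with $d\ge2$. In the Fleming–Viot system $X=(X^1,\dots,X^N)$, the particles move as independent Brownian motions. A particle that reaches $\partial D$ dies and jumps to one of the other $N-1$ particles, chosen uniformly. Let $\tau_k$ be the jump times and $\tau_\infty=\lim\tau_k$. The event $\{\tau_\infty<\infty\}$ is called *extinction*.

A bounded domain has Lipschitz constant $L$ if its boundary is covered by finitely many balls, in each of which the domain is the region above an $L$-Lipschitz graph. Let $L^*(N,d)$ be the supremum of those $L$ for which extinction has probability zero in every such domain, from every initial configuration.

The best previous results are the following.

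- Bieniek, Burdzy and Finch [BBF] proved $L^*(N,d)\ge c(N,d)$, where $c(N,d)$ increases to $(d-1)^{-1/2}$ as $N\to\infty$.
- Grigorescu and Kang [GK] proved non-extinction for all $N$ under cone conditions with a sufficiently wide interior cone. Burdzy and Engländer [BE] work with $L<1$ and note that the general Lipschitz case is unknown.
- Kwaśnicki [K] proved non-extinction for $N=2$ in every bounded domain, so $L^*(2,d)=\infty$.
- Lin and Lu [LL] constructed, for each $N\ge3$, a bounded domain in $\mathbb R^3$ in which extinction has positive probability. It is a ball with infinitely many balls removed, so it is not Lipschitz.

For $N\ge3$, the known lower bounds on $L^*$ thus stay bounded as $N\to\infty$, and no upper bound was known. We remove the restriction on $L$ for large $N$. We also show that, when $d\ge 3$, it cannot be removed for any fixed $N\ge3$.

Write $\delta(x)=\operatorname{dist}(x,D^c)$. A bounded domain is *$J$-John* if every $x\in D$ is joined to a fixed $x_0\in D$ by a curve $\gamma$, parametrized by arclength from $x$, with $\delta(\gamma(s))\ge s/J$.

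**Theorem 1.** We have $\tau_\infty=\infty$ almost surely, from every initial configuration, in each of these cases:

(a) $D$ is a bounded Lipschitz domain with arbitrary constant $L$, and $N\ge \exp(C_d(1+L))$;

(b) $D$ is a bounded $J$-John domain, and $N\ge N_0(d,J)$.

**Theorem 2.** For every $N\ge3$ and $d\ge3$ there is a bounded Lipschitz domain in $\mathbb R^d$, with $C^\infty$ boundary except at one point, in which $\tau_\infty<\infty$ almost surely from every initial configuration.

In particular,
$$c_d\log N-1\le L^*(N,d)<\infty\qquad(N\ge3,\ d\ge3).$$
The lower bound also holds for $d=2$. We do not determine the true growth of $L^*$, or whether $L^*(N,2)$ is finite.

Theorem 2 uses an idea of [LL]: an asymmetric periodic killing rate produces a current at third order in its amplitude. We prove the form of this fact that we need.

Throughout, $B$ is Brownian motion, $\zeta$ is its exit time from the domain, and $P_t$ is the killed semigroup. We often use the standard *chain estimate*: Brownian motion follows a chain of $k$ well-overlapping balls with comparable consecutive radii, at the natural time scales, with probability at least $c^k$.

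## 2. Proof of Theorem 1

Let $\mu_t$ be the empirical measure, $n_t$ the number of jumps by time $t$, and $\vartheta=1-1/N$. Put $\gamma_t(f)=\vartheta^{n_t}\mu_t(f)$ for $t<\tau_\infty$, and $\gamma_t(f)=0$ otherwise. This is the estimator studied in [V, CDGR]. We need an exponential bound for it that does not assume non-extinction.

**Lemma 1.** For Borel $f:D\to[0,1]$ and $0<\eta\le1$,
$$\mathbb P\big(|\gamma_T(f)-\mu_0(P_Tf)|\ge\eta\big)\le2e^{-N\eta^2/12}.$$

*Proof.* For $|u|\le1/2$, set $a_i(t)=u\vartheta^{n_t}P_{T-t}f(X^i_t)$ and $\Pi_t=\prod_i(1+a_i(t))$. Between jumps, $\Pi$ is a product of independent bounded martingales, and $a_i$ vanishes when particle $i$ dies.

If that death causes jump number $k+1$, then $\Pi$ is multiplied on average by
$$\Big(1+\frac1N\sum_{j\ne i}a_j\Big)\prod_{j\ne i}\frac{1+\vartheta a_j}{1+a_j}
\le\exp\Big(\frac1N\sum_{j\ne i}\frac{a_j^2}{1+a_j}\Big)\le e^{2u^2\vartheta^{2k}}.$$
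Hence $\mathbb E\Pi_{T\wedge\tau_k}\le\Pi_0e^{2Nu^2}$. On $\{\tau_\infty\le T\}$ we have $\Pi_{\tau_k}\to1$. Since $a-a^2\le\log(1+a)\le a$ for $|a|\le 1/2$, it follows that
$$\mathbb E\exp\big(Nu[\gamma_T(f)-\mu_0(P_Tf)]\big)\le e^{3Nu^2}.$$
Take $u=\pm\eta/6$. ∎

**Lemma 2.** There are $A\ge1$ and $p\in(0,1/2)$ such that, with $t=Ar^2$,
$$\mathbb P_0\Big(\sup_{s\le t}|B_s|<r/2\Big)\ge p,\tag{1}$$
$$\mathbb P_x(\zeta>t,\ \delta(B_t)\ge2r)\ge p\,\mathbb P_x(\zeta>t)^{3/2}-o(1),\tag{2}$$
uniformly in $x\in D$ as $r\to0$. We may take $p=e^{-C_d(1+L)}$ in case (a), and $p=p(d,J)$ in case (b).

*Proof.* The probability in (1) is at least $e^{-C_dA}$, so only (2) needs proof.

(a) Take $A=1+L$. Choose $r_*$ so that each ball $B(x,3r_*)$, $x\in D$, lies in $D$ or in a chart. Let $e$ be the upward direction of that chart, or any unit vector in the first case. The event
$$E=\Big\{\zeta>t,\ \sup_{s\le t}|B_s-x|<r_*\Big\}$$
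has probability $\mathbb P_x(\zeta>t)-o(1)$.

Let $E'$ be its image under adding the path $s\mapsto2Ar(s/t)e$. For small $r$, paths in $E'$ stay in $D$ and end in $\{\delta\ge2r\}$. The shift has squared Cameron–Martin norm $4A$. The Cameron–Martin formula and Hölder's inequality give $\mathbb P(E)\le e^{4A}\mathbb P(E')^{2/3}$, which proves (2).

(b) We use a version of the box argument of [BB]. Take $A=1$ and rescale so that $r=1$; then $\delta(x_0)$ is large. John curves give two estimates, with constants depending only on $d$ and $J$.

First, if $\delta(z)\ge2^{-j}$, $j\ge1$, and $s\in[1/2,1]$, the chain estimate gives
$$\mathbb P_z(\zeta>s,\ \delta(B_s)\ge2)\ge c^j.$$
Second, for $z\in D$ and $\epsilon\le1$, the ball $B(z,4J\epsilon)$ contains a ball of radius $\epsilon$ on which $\delta\ge\epsilon$. So the probability of staying in $\{0<\delta<\epsilon\}$ for time $s$ is at most $Ce^{-cs/\epsilon^2}$.

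Let $E_j$ be the event that $B$ reaches $\{\delta\ge2^{-j}\}$ before $\zeta$ and by time $1/(2j)$. It holds surely for large $j$. Decomposing according to the least such $j$ gives
$$\mathbb P_x(\zeta>1)\le C\sum_{j\ge1}e^{-c4^j/j^2}\,\mathbb P_x(E_j).$$
By the first estimate, $\mathbb P_x(E_j)\le c^{-j}\,\mathbb P_x(\zeta>1,\ \delta(B_1)\ge2)$. The resulting series converges, and (2) follows. ∎

Put $\rho_t=\max_i\delta(X^i_t)$. This process is continuous on $[0,\tau_\infty)$.

**Lemma 3.** Fix $m_0>0$, let $r$ be sufficiently small, and put $t=Ar^2$. Suppose that $j\ge1$ particles start in $\{\delta\ge r\}$ and that $m:=\mu_0(P_t1)\ge m_0$. Outside an event of probability at most
$$(1-p)^j+4\exp(-Np^2m_0^3/192),$$
we have $\tau_\infty>t$, $\inf_{s\le t}\rho_s\ge r/2$, and $\mu_t(\delta\ge2r)\ge p\sqrt{m_0}/4$.

*Proof.* By (1), one of the $j$ particles stays within $r/2$ of its starting point, except with probability at most $(1-p)^j$.

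Apply Lemma 1 to $1$ and to $1_{\{\delta\ge2r\}}$, with $\eta=pm_0^{3/2}/4$. Outside the exceptional events, (2) and Jensen's inequality give
$$\gamma_t(1_{\{\delta\ge2r\}})\ge pm^{3/2}-2\eta\ge pm^{3/2}/2,\qquad \gamma_t(1)\le2m.$$
The first inequality forces $\tau_\infty>t$. Dividing it by the second gives the last claim. ∎

**Lemma 4.** Suppose $N\ge\max(C,p^{-60})$, where $C$ is a suitable absolute constant. There are $q>0$ and an integer $n_*$, with $qn_*>3$, such that the following holds. From every configuration with $\rho_0$ sufficiently small, with probability at least $q$, the process $\rho$ reaches $2^{n_*}\rho_0$ before $\tau_\infty$ and before reaching $\rho_0/8$.

*Proof.* Let $r=\rho_0/2$, $t=Ar^2$, $k=\lceil N^{3/4}\rceil$ and $f_0=N^{-1/4}$. Call a particle with $\delta=2r$ the leader. We first reach a configuration that has a particle in $\{\delta\ge r\}$ and satisfies $\mu(P_t1)\ge pf_0$.

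If $\mu_0(P_t1)\ge1/2$, this already holds. Otherwise, by Chebyshev's inequality, at least $k$ of the other initial particles die by time $t$ with probability at least $1/2$. Require also that the first $k$ jumps land on the leader, and that the leader and these $k$ copies each stay within $r/2$ of their starting points for time $t$.

This has probability at least $\frac12p(p/N)^k$. It keeps $\rho\ge r$ up to $\tau_k$ and leaves at least $k$ particles in $\{\delta\ge r\}$ at that time. By (1), we then have $\mu(P_t1)\ge pf_0$.

Now apply Lemma 3 successively with radii $2^ir$ and $m_0=pf_i$, for $0\le i\le n_*$, where
$$f_{i+1}=\sqrt{f_*f_i},\qquad f_*=p^3/16.$$
At each step $i\ge1$ we may take $j\ge Nf_i$. The $f_i$ increase, and $f_i\ge f_*/2$ for $i\ge\log N$. The total failure probability is therefore at most
$$1-p+5(1+\log N)e^{-cp^5N^{1/4}}+5n_*e^{-cp^{14}N}.$$
Here $p^5N^{1/4}\ge N^{1/6}$ and $p^{14}N\ge N^{23/30}$. Choose $n_*=\lfloor\exp(cN^{23/30}/2)\rfloor$. For large $N$ the failure probability is at most $1-p/2$. So we may take $q=\exp(-CN^{3/4}\log N)$, and $qn_*>3$ because $23/30>3/4$. ∎

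*Proof of Theorem 1.* Suppose $\rho_0\ge r$. With probability at least $c(N,d)>0$, the leader stays within $r/2$ of its starting point for time $r^2$, and every particle that dies in that time lands on the leader and then survives. Thus $\mathbb P(\tau_\infty>r^2)\ge c(N,d)$.

Apply Lévy's zero–one law to the events $\{\tau_\infty\le T\}$, $T$ rational. It shows that $\rho_t\to0$ as $t\uparrow\tau_\infty$, almost surely on $\{\tau_\infty<\infty\}$.

Starting from any rational time, divide the evolution into stages, each ending when $\rho$ has been multiplied by $2^{n_*}$ or by $1/8$. Count an unfinished stage as a decrease. While $\rho$ is small, the increments of $\log_2\rho$ are bounded and have conditional mean at least $qn_*-3>0$. By the strong law for martingale differences, $\rho$ cannot remain small and tend to zero. Hence $\tau_\infty=\infty$ almost surely. ∎

## 3. A current whose sign can be controlled

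Fix $N\ge3$ and $d\ge3$. From now on, constants depend only on $N$ and $d$ unless stated otherwise.

The domain in Theorem 2 will be the cone $\{y>|x|\}$ with thin vertical needles removed. The needles imitate a killing rate. To obtain an epigraph, that rate must be nonincreasing in $y$, so it cannot oscillate vertically to drive the particles downward. Instead we use a *horizontal* current to hold the particles near $y=2|x|$. Their height then behaves like a one-dimensional Brownian motion and reaches zero.

For functions of $(\xi_i,y_i)_{i\le N}\in(\mathbb R^2)^N$, let $f^{i\to j}$ denote $f$ with particle $i$ placed at particle $j$. Define
$$K_if=\sum_{j\ne i}(f^{i\to j}-f),\qquad L_0=\sum_i(\partial_{\xi_i}^2+K_i),\qquad \mathsf A_W=\sum_iW(\xi_i)K_i.$$
Bars denote averages over particles. Note that $L_0\bar\xi=L_0\bar y=0$.

Let $\mathcal P$ be the span of the functions $P(\xi)e^{\mathrm ik\cdot\xi}$, where $k\in\mathbb R^N$ and $P$ is a polynomial in the differences $\xi_i-\xi_j$. Let $\mathcal P'$ be the span of the functions $(y_i-y_j)f$ with $f\in\mathcal P$. If $W$ is a trigonometric polynomial, then $\mathsf A_W$ preserves both spaces, $\mathsf A_W\bar\xi\in\mathcal P$, and $\mathsf A_W\bar y\in\mathcal P'$.

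In the system generated by $L_0$, the genealogy is independent of the motion, and the time back to a common ancestor has an exponential tail. Consequently, for $f$ in either space, $e^{tL_0}f$ converges to a constant $\langle f\rangle$. This constant is zero on $\mathcal P'$ and on terms with $\sum k_i\ne0$.

Each such $f$ lies in a finite-dimensional $L_0$-invariant subspace. Therefore
$$\mathsf Rf=\int_0^\infty(e^{tL_0}f-\langle f\rangle)\,dt$$
belongs to the same space as $f$, and $L_0\mathsf Rf=\langle f\rangle-f$. Put
$$\mathsf J_k(W)=\langle\mathsf A_W(\mathsf R\mathsf A_W)^{k-1}\bar\xi\rangle.$$

**Lemma 5.** There are rational $a,b>0$, a sign $\iota$, and $\kappa>0$ such that
$$W_s(\xi)=\cos a\xi+\cos b\xi+s\big(\iota\sin((a+b)\xi)-2\big)$$
satisfies $\mathsf J_1(W_s)=\mathsf J_2(W_s)=0$ and $\mathsf J_3(W_s)=\kappa s$ for all real $s$.

*Proof.* Assume $a/b\notin\{1/2,1,2\}$, and in this proof write $c=-a-b$ and $\nu=N-1$.

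The quantity $\mathsf J_k$ is homogeneous of degree $k$ in the Fourier coefficients of $W$. It is invariant under translation of $W$ and changes sign under reflection. So, for $k\le3$, only the frequency triples $\pm(a,b,c)$ contribute. Writing $\mathsf A_p$ for $\mathsf A_{e^{\mathrm ip\xi}}$, we obtain $\mathsf J_1=\mathsf J_2=0$ and $\mathsf J_3=\iota s\operatorname{Re}\mathsf C(a,b)/4$, where
$$\mathsf C(a,b)=\sum\big\langle\mathsf A_{p_3}\mathsf R\mathsf A_{p_2}\mathsf R\mathsf A_{p_1}(\mathrm i\bar\xi)\big\rangle.$$
The sum is over the six orderings of $(a,b,c)$.

We use Fourier elimination as in [LL]. Let $[k_1,\dots,k_m]$ be the average of $\exp(\mathrm i\sum_l k_l\xi_{j_l})$ over distinct indices $j_1,\dots,j_m$. A star on an entry denotes the derivative in that entry, so $\mathrm i\bar\xi=[0^*]$. Let $k^{ij}$ be the list in which entries $i$ and $j$ are replaced by their sum. Direct averaging gives
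$$L_0[k]=-(|k|^2+m(m-1))[k]+2\sum_{i<j}[k^{ij}],\tag{3}$$
$$\mathsf A_p[k]=m(N-m)[k,p]+2\sum_{i<j}[k^{ij},p]-\nu\sum_i[k+pe_i].\tag{4}$$

By (3), both $\mathsf R$ and $\langle\cdot\rangle$ are computed by successive divisions by numbers $|k|^2+m(m-1)$. Thus $\mathsf C$ is a real rational function. It suffices to prove that $\mathsf C\not\equiv0$. We show that it has a double pole along the complex conic
$$\Theta:=a^2+b^2+2=0.$$
The only denominator divisible by $\Theta$ is $\Theta$ itself. It occurs only when $p_3=c$, in the second application of $\mathsf R$.

From (3) and (4),
$$\mathsf R\mathsf A_a[0^*]=\frac{\nu}{a^2+2}\Big([0^*,a]-[a^*]+\frac2a[a]\Big),$$
$$\mathsf A_b([0^*,a]-[a^*])=2(\nu-1)[0^*,a,b]+(2-\nu)[a^*,b]-\nu[b^*,a]-\nu[0^*,a+b]+\nu[(a+b)^*].$$
Also $\mathsf R[a,b]=\varphi/\Theta$, where $\varphi=[a,b]+2[a+b]/c^2$.

On the conic, the coefficients of $\Theta^{-2}$ in $\mathsf R[a^*,b]$, $\mathsf R[b^*,a]$ and $\mathsf R[0^*,a,b]$ are therefore
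$$-2a\varphi,\qquad-2b\varphi,\qquad-(a+b)\varphi.$$
The other terms have at most simple poles. With the coefficients displayed above, these three contributions sum to $2(b-a)\varphi$. Adding the ordering $(b,a,c)$ gives
$$\Theta^2\mathsf C\big|_{\Theta=0}=2\nu(b-a)\Big(\frac1{a^2+2}-\frac1{b^2+2}\Big)\langle\mathsf A_c\varphi\rangle.\tag{5}$$

Let $g(k)=1/(1+k^2)$. By (3),
$$\langle[k,-k]\rangle=g(k),\qquad \langle[a,b,c]\rangle=\frac{2(g(a)+g(b)+g(c))}{a^2+b^2+c^2+6}.$$
By (4),
$$\langle\mathsf A_c\varphi\rangle=2(N-2)\big(\langle[a,b,c]\rangle-g(c)\big)-\nu\big(g(a)+g(b)\big).$$
On the conic $g(a)+g(b)=0$, so this equals
$$-\frac{2(N-2)(c^2+2)}{(c^2+1)(c^2+4)}.$$
Hence (5) is not identically zero. Choose rational $a,b$ with $\mathsf C(a,b)\ne0$, and let $\iota$ be its sign. ∎

## 4. Descent under a killing rate

Write $z=(x,y)\in\mathbb R^{d-1}\times\mathbb R$ and $r=|x|$. Put
$$\mathcal C=\{y>r\},\qquad\Gamma=\{r<y<3r\}.$$
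For a large parameter $M$, set
$$\alpha=M^{-3/10},\qquad\omega=M^{-4},\qquad\Lambda=(\log M)^5,\qquad T=\exp((\log M)^7).$$
Choose $\lambda\in[M^{10},2M^{10}]$ such that $M\log\lambda$ is a period of all the $W_s$. Take smooth $[0,1]$-valued functions $\theta$ and $\beta$ as follows.

- $\theta(\lambda r)=\theta(r)$, $\theta=0$ on $[1-2\omega,1+2\omega]$, and $\theta=1$ outside $\bigcup_{k\in\mathbb Z}\lambda^k[1-3\omega,1+3\omega]$.
- $\beta$ is nonincreasing, equals $1$ on $(-\infty,3]$, and vanishes on $[3+\omega,\infty)$.

On $\{y>0\}$ define the smooth function
$$V(z)=\frac{(N-1)M^2}{2r^2}\,\theta(r)\,\beta(y/r)\,\big(1+\alpha W_{y/r-2}(M\log r)\big),$$
with $V=0$ on the axis. Then $V\ge0$ and $V(\lambda z)=\lambda^{-2}V(z)$. Since $\partial_sW_s<0$,
$$\partial_yV<0\quad\text{wherever }V>0.\tag{6}$$
In the *soft system*, particles die at rate $V$ and jump as before.

**Proposition 6.** Let $M$ be large. Start the soft system with all particles within $1/M$ of a point satisfying $1/4\le r\le3$ and $|y/r-2|\le1-3\Lambda/M$. With probability at least $c/M$, there is a finite time at which all heights are below $e^{-\sqrt T}$, and until then all particles stay in $\Gamma\cap\{y<M^8\}$.

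*Proof.* **Step 1: test functions.** For configurations in $\Gamma$, set
$$\xi_i=M\log r_i,\qquad\varrho=e^{\bar\xi/M},\qquad\ell=\varrho/M,\qquad s=\bar y/\varrho-2,\qquad s_i=y_i/r_i-2,$$
$$\mathfrak d=\max_{i,j}\big(|\xi_i-\xi_j|+|y_i-y_j|/\ell\big).$$
Change time by multiplying the generator by $2\ell^2$. All times in this proof refer to the new clock. With $w_i=(\varrho/r_i)^2$, the generator becomes
$$\mathcal L=\sum_i\Big\{w_i\Big[\partial_{\xi_i}^2+\frac{d-3}M\partial_{\xi_i}+\theta(r_i)(1+\alpha W_{s_i}(\xi_i))K_i\Big]+\ell^2\partial_{y_i}^2\Big\}.$$

We work where $\mathfrak d\le(\log M)^{17}$, and write $\tilde O$ for bounds up to a fixed power of $\log M$. In this region,
$$w_i=1-2(\xi_i-\bar\xi)/M+\tilde O(M^{-2}),\qquad s_i=s+O(\mathfrak d/M).$$
Define
$$\Xi=\sum_{k=0}^3(\alpha\mathsf R\mathsf A_{W_s})^k\bar\xi,\qquad
Y=\sum_{k=0}^3(\alpha\mathsf R\mathsf A_{W_s})^k\bar y-\frac2M\mathsf R\sum_i(\xi_i-\bar\xi)K_i\bar y.$$
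Here the operators are applied with $s$ fixed, and then $s=\bar y/\varrho-2$ is substituted. The dependence on $s$ is polynomial. We have
$$\Xi=\bar\xi+\tilde O(\alpha),\qquad Y=\bar y+\ell\,\tilde O(\alpha),\qquad\partial_{y_i}Y=1/N+\tilde O(\alpha).$$
The jumps of $\Xi$, and its derivatives $\partial_{\xi_i}$ and $\ell\partial_{y_i}$, are $\tilde O(1)$. Those of $Y$ are $\tilde O(\ell)$, and those of $s$ are $\tilde O(1/M)$.

Let $I=\sum_i(1-\theta(r_i))$. Then
$$\mathcal L\Xi=\kappa\alpha^3s+\tilde O(M^{-1}+I),\qquad\mathcal LY=\ell\,\tilde O(M^{-6/5}+I).\tag{7}$$
Indeed, under $L_0+\alpha\mathsf A_{W_s}$ the two sums telescope, with remainders of order $\alpha^4=M^{-6/5}$. The constant terms are given by Lemma 5 for $\Xi$, and they vanish for $Y$. The last term of $Y$ cancels the first-order effect of $w_i-1$ on $\bar y$. Every other error in $\mathcal LY/\ell$, including those from the variation of $s$, contains a factor $\alpha/M$, $M^{-2}$ or $I$. Every other error in $\mathcal L\Xi$ contains a factor $1/M$ or $I$.

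To absorb $I$, let $\psi$ be the convolution of $\frac12e^{-|\xi|}$ with $1-\theta(e^{\xi/M})$, and put $H=\sum_i\psi(\xi_i)$. Then $\psi,\psi'=O(M^{-3})$ and $\psi''=\psi-(1-\theta)$. Hence
$$\mathcal LH\le-I/2+O(M^{-3}).\tag{8}$$

Put $S=\log(Y/2)-\Xi/M$, so that $S=\log(1+s/2)+o(1/M)$. Define
$$\Phi_0=\sqrt Y\exp(M^{-1/2}H),\qquad\Phi_\pm=\exp(\pm M^{1/20}S+M^{-1/2}H).$$
Concavity gives
$$\frac{\mathcal L\sqrt Y}{\sqrt Y}\le\frac{\mathcal LY}{2Y}-\frac{\ell^2}{4Y^2}\sum_i(\partial_{y_i}Y)^2.$$
Since $Y/\ell\asymp M$, (7) and (8) imply
$$\mathcal L\Phi_0\le-cM^{-2}\Phi_0.\tag{9}$$
They also imply $\mathcal LS=-\kappa\alpha^3s/M+\tilde O(M^{-2}+I/M)$, and hence
$$\mathcal L\Phi_\pm/\Phi_\pm\le\mp\kappa sM^{-1.85}+\tilde O(M^{-1.9}).$$
Thus $\mathcal L\Phi_\pm\le\Phi_\pm$ throughout the region, and
$$\mathcal L\Phi_\pm\le-M^{-2}\Phi_\pm\quad\text{when }\pm s\ge1/4.\tag{10}$$
We will also use $\mathcal L\log\Phi\le\mathcal L\Phi/\Phi$.

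**Step 2: the diameter.** Suppose $(\log M)^2\le u\le(\log M)^8$ and initially $\mathfrak d\le u^2$. We claim that
$$\mathbb P(\mathfrak d>C_1u^2\text{ before time }t\text{ and before leaving }\Gamma)\le C(1+t)e^{-cu}.\tag{11}$$

Stop the system when $\mathfrak d>C_1u^2$ or a particle leaves $\Gamma$. Until then all jump rates are bounded, and each ordered pair has rate at least $1/2$ when $I\le1/4$. By (8), the expected time with $I>1/4$ in a unit interval is $O(M^{-3})$. So in each unit interval, with conditional probability at least $c$, either the system is stopped or the only jumps are one jump of each other particle onto particle 1.

Outside an event of probability $C(1+t)e^{-cu}$, the following therefore hold up to time $t$ and before stopping.

- Every window of length $u$ contains such a unit interval.
- Every window of length at most $u$ contains at most $Cu$ jumps.
- In every such window, the continuous parts of $\xi_i$ and $y_i/\ell$ oscillate by at most $Cu$, with $\ell$ taken at the start of the window.

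Each ancestral line thus moves by $O(u^2)$ in $\xi$ within a window. In particular $\ell$ changes only by a factor $1+o(1)$, which justifies the bound for $y_i/\ell$. Any two particles either have a common ancestor within the preceding window, or descend within that window from the initial configuration. This proves (11) for a suitable $C_1$.

**Step 3: reaching $|s|\le1/2$.** Take $u=(\log M)^2$, so that $u^2=o(\Lambda)$. Initially $|s|\le1-2\Lambda/M$. Suppose $s>1/2$; the case $s<-1/2$ is treated in the same way with $\Phi_-$.

Stop when $s\le1/2$, or $s\ge1-\Lambda/M$, or $\bar y\ge M^6$, or $\mathfrak d>C_1u^2$, or the time reaches $M^6$. Until then all particles are in $\Gamma$.

By (10), $\log\Phi_++t/M^2$ is a supermartingale. The range of $\log\Phi_+$ has length $O(M^{1/20})$. At the outer barrier it exceeds its initial value by at least $cM^{1/20}/M$. So the outer barrier is reached with probability at most $1-c/M$, and the time limit with probability $O(M^{-3})$.

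By (9) and (11), the height and diameter limits are also reached with probability $O(M^{-3})$. With probability at least $c'/M$, we therefore stop with $|s|\le1/2$ and none of the other limits reached.

**Step 4: descent.** Now take $u=(\log M)^8$. Stop when $\bar y\le\frac12e^{-\sqrt T}$ or when one of the following occurs.

- $|s|\ge3/4$. By (10), $\mathcal L\Phi_\pm\le\sup_{\pm s\le1/4}\Phi_\pm$. So this has probability at most $CT\exp(-cM^{1/20})$.
- $\bar y\ge M^7$. By (9), this has probability at most $CM^{-1/2}$.
- $\mathfrak d>C_1u^2$. By (11), this has probability at most $CTe^{-cu}$.
- The time reaches $T$. Applying (9) to $\log\Phi_0$ bounds the expected stopping time by $CM^2\sqrt T$. So this has probability at most $CM^2/\sqrt T$.

All four probabilities tend to zero as $M\to\infty$. ∎

## 5. Replacing the killing rate by a Lipschitz graph

Imitating a potential by small obstacles is classical [CM]. We need the obstacles to form a subgraph.

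Let $G\ge0$ be a $\mathbb Z^{d-1}$-periodic solution of $\frac12\Delta G=1-\sum_{k\in\mathbb Z^{d-1}}\delta_k$. It belongs to $W^{1,1}_{\rm loc}$. Since $d-1\ge2$, it tends to $+\infty$ at the lattice points.

Mollify $n^{-2}G(nx)$ at a sufficiently small scale. This gives smooth periodic functions $G_n\ge0$ such that
$$G_n\to0\text{ in }W^{1,1}_{\rm loc},\qquad\tfrac12\Delta G_n=1-m_n,\qquad G_n\ge n\text{ on }\operatorname{supp}m_n,$$
where $m_n\ge0$ has mean one.

Define $g_n(z)=V(z)G_n(x)$ for $1\le r\le\lambda$, and extend it by $g_n(\lambda z)=g_n(z)$. The extension is smooth, because $\theta$ vanishes near the powers of $\lambda$. In the slab $1\le r\le\lambda$, we have $V\le1/n$ on $\{g_n<1\}\cap\operatorname{supp}m_n$. By this and scaling,
$$\eta_n:=g_n+|\nabla g_n|+\big|\tfrac12\Delta g_n-V\big|1_{\{g_n<1\}}\to0\quad\text{in }L^1_{\rm loc}(\mathcal C).\tag{12}$$

Choose smooth $\phi_n\ge0$ with $\phi_n(1)=1$, with $\phi_n=0$ on $[1+1/n,\infty)$, and with $\phi_n'<0$ elsewhere. Put
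$$D_n=\{z\in\mathcal C:\ g_n(z)+\phi_n(y/r)<1\}.$$
For $x\ne0$, the defining function is at least $1$ at $y=r$ and vanishes at $y=4r$. By (6), its $y$-derivative is negative wherever the function is positive. Hence
$$D_n=\{y>F_n(x)\},\qquad|x|\le F_n(x)\le4|x|,\qquad F_n(\lambda x)=\lambda F_n(x),$$
with $F_n$ smooth away from $0$. Its gradient is bounded by scale invariance, so **$F_n$ is Lipschitz**. Outside $\operatorname{supp}V$, the domain $D_n$ coincides with $\mathcal C$.

**Lemma 7.** Fix $M$.

(a) Let $O\subset\mathcal C$ and $O'$ be open. Let $\mathcal E$ be the event that, at some time before $\tau_\infty$, all particles are in $O'$ and none has left $O$. If configurations $\mathbf z_n$ converge to $\mathbf z\in(\mathcal C\setminus\operatorname{supp}V)^N$, then
$$\liminf_n\mathbb P^{D_n}_{\mathbf z_n}(\mathcal E)\ge\mathbb P^{\rm soft}_{\mathbf z}(\mathcal E).$$

(b) If $z_n\to z\in\mathcal C$, then $\liminf_n\mathbb P_{z_n}(\zeta_{D_n}<t)$ is at least the probability that Brownian motion from $z$ is killed at rate $V$ before time $t$ and before leaving $\mathcal C$.

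*Proof.* By exhaustion, it suffices to consider paths in a compact subset of $\mathcal C$. There $\phi_n(y/r)=0$ for large $n$. Multiply $V$ and $g_n$ by a smooth cutoff equal to one near this set. Then (12) holds in $L^1(\mathbb R^d)$, by the same argument. Let $\zeta_n$ be the hitting time of $\{g_n\ge1\}$, and set
$$b_n(z)=g_n(z)+\mathbb E_z\int_0^\infty e^{-t}\eta_n(B_t)\,dt.$$
Then $b_n\to0$ in $L^1$, and locally uniformly off $\operatorname{supp}V$.

Suppose $z_n\to z$ and $b_n(z_n)\to0$. Realize the motions as $z_n+B$ on one Wiener space. Let $\Psi$ be a bounded random variable whose martingale representation has a bounded integrand. Such variables are dense in $L^2$. Itô's formula gives
$$\mathbb E[\Psi g_n(z_n+B_{t\wedge\zeta_n})]=\mathbb E\Big[\Psi\int_0^{t\wedge\zeta_n}V(z+B_u)\,du\Big]+o(1).$$
For $t>0$, the left side equals $\mathbb E[\Psi1_{\{\zeta_n\le t\}}]+o(1)$, because $g_n\to0$ in $L^1$.

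Every weak limit $Z_t$ of $1_{\{\zeta_n>t\}}$ in $L^2(e^{-t}dt\otimes\mathbb P)$ therefore solves
$$Z_t=1-\int_0^tV(z+B_u)Z_u\,du.$$
So $Z_t=\exp(-\int_0^tV(z+B_u)\,du)$. Thus the path and $\zeta_n$ converge jointly in law to a Brownian path and its killing time at rate $V$.

From arbitrary starting points, $b_n(z_n+B_u)\to0$ in probability for each $u>0$. Applying the preceding result at time $u$, and letting $u\downarrow0$, proves (b).

For (a), apply the result to the $N$ independent motions. The limiting death times have no finite ties. Hence the first death time, the dying particle, and the paths up to that time converge jointly.

Each particle's death time is independent of the other paths and is bounded away from zero in probability. Since $b_n\to0$ in $L^1$, the values of $b_n$ at the survivors' positions tend to zero in probability. By Skorokhod representation the argument can therefore be iterated, and the evolution through any fixed number of jumps converges in law. The event that $\mathcal E$ occurs before the $k$-th jump is open. Let $k\to\infty$. ∎

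## 6. Recovery from arbitrary configurations

For fixed $n$ the domain is self-similar, so the approximation in Lemma 7 does not improve at smaller scales. We need an estimate that holds from every configuration.

Put $\|z\|=\max(r,y/4)$, $\|X\|=\max_i\|X^i\|$, and $v=y-r$. For a small constant $\varepsilon=\varepsilon(N,d)$, let
$$U=D_n\cap\big(\{r<1-\omega,\ y<4\}\cup\{r<1+\omega,\ v<\varepsilon\omega\}\big).$$
Split $D_n\cap\partial U$ into
$$E_{\rm bad}=\{r=1+\omega,\ 0<v<\varepsilon\omega\}$$
and the remainder $E_{\rm good}$. Every point of $E_{\rm good}$ is the centre of a ball of radius $\varepsilon\omega/2$ contained in $\mathcal C\setminus\operatorname{supp}V$.

**Lemma 8.** Let $\varepsilon$ be small enough. For every $n$ and every start with $\|X_0\|\le1/2$, the probability that the first visit of a particle to $D_n\setminus U$ occurs before $\tau_\infty$ and in $E_{\rm bad}$ is at most $1/2$.

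*Proof.* Let $h(z)$ be the probability that Brownian motion from $z$ leaves $U$ at a point of $D_n$. Let
$$Q=\{1\le r\le1+\omega,\ 0<v\le\varepsilon\omega\}.$$
Near $Q$ the domain is the smooth part of the cone, and $D_n$ is contained in every supporting half-space of the cone. Hence, for $z\in Q$,
$$v/\omega\le C\varepsilon h(z),\qquad\mathbb P_z(\zeta>t)\le Cv/\sqrt t.\tag{13}$$
Let $f=((r-1)_+/\omega)^2$. On $U$ it vanishes off $Q$ and satisfies $0\le f\le1$, $|\nabla f|\le2/\omega$ and $|\Delta f|\le C/\omega^2$.

Run independent motions from $z_1,\dots,z_N\in U$ until the first time $\sigma$ at which one leaves $U$. Write $f_i(t)$ for the value of $f$ along motion $i$. For every stopping time $\sigma'\le\sigma$,
$$\mathbb Ef_i(\sigma')\le f_i(0)+C\varepsilon h(z_i).\tag{14}$$
To see this, wait until motion $i$ enters $Q$. Its drift during the next $\omega^2$ units of time contributes at most $C\omega^{-2}\mathbb E(\zeta\wedge\omega^2)\le Cv/\omega$. It survives longer with probability at most $Cv/\omega$. Now use (13) and the martingale property of $h$.

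Suppose $f_1(0)$ is the largest initial value. We use
$$\max_if_i\le f_1+\sum_{j>1}(f_j-f_1)_+.$$
Let $\sigma_j$ be the first time motions $1$ and $j$ are both in $Q$. If $\sigma_j=0$, then $(f_j-f_1)_+$ vanishes at $\sigma_j$. Otherwise $f_j(0)=0$, and (14) bounds the expectation of $(f_j-f_1)_+$ at $\sigma_j\wedge\sigma$ by $C\varepsilon h(z_j)$.

After $\sigma_j$, the remaining lifetimes satisfy $\mathbb P(\zeta^1\wedge\zeta^j>t)\le Cv_1v_j/t$. By the Burkholder–Davis–Gundy inequality, the further expected change in $(f_j-f_1)_+$ is at most
$$C\omega^{-1}\mathbb E\sqrt{\zeta^1\wedge\zeta^j}\le C(v_1+v_j)/\omega.$$
Using (13) again, we obtain
$$\mathbb E\max_if_i(\sigma)\le\max_if_i(0)+C\varepsilon\sum_ih(z_i).\tag{15}$$

Now stop the particle system at its first visit to $D_n\setminus U$. The sum $\sum_ih(X^i)$ is bounded by $N$ and is a martingale between jumps. Each jump multiplies it on average by $N/(N-1)$. The expected sum of its values just after jumps is therefore at most $N^2$.

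Jumps never increase $\max_if(X^i)$, which starts at $0$ and equals $1$ at a bad exit. Summing (15) bounds the probability of a bad exit by $C\varepsilon(N+N^2)$. ∎

Fix such an $\varepsilon$.

**Lemma 9.** Let $M$ be large and $n\ge n_0(M)$. Suppose $\|X_0\|\le2$ and some particle is in $E_{\rm good}$. With probability at least $e^{-C\Lambda}$, all heights fall below $e^{-\sqrt T}$ before $\tau_\infty$ and before any height reaches $M^8$.

*Proof.* We first show that, with probability at least $M^{-C}$ and with $\|X\|<10$ throughout, all particles gather in a ball $\overline B(w,\varepsilon\omega/4)$, where
$$B(w,\varepsilon\omega/2)\subset\mathcal C\setminus\operatorname{supp}V,\qquad\operatorname{dist}(w,\Gamma)\le C\omega,\qquad\tfrac12\le r(w)\le2.\tag{16}$$
Let $\mathcal C_0=\{y>(3+\omega)r\}$, which is contained in $D_n$.

*Case A: some particle is in $\mathcal C_0$, at distance at least $\omega$ from $\partial\mathcal C_0$.* Call it the leader, and take $w$ with $r=1/2$ and $y=3/2+10\omega$. By the chain estimate, with probability at least $M^{-C}$ the leader keeps distance $\omega/2$ from $\partial\mathcal C_0$, stays in $\{\|z\|<5\}$, and is in the target ball at time $1$.

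Each other particle, with probability at least $c$, dies by time $1/2$ without leaving $\{\|z\|<10\}$ and lands on the leader. It then stays in $\mathcal C_0\cap\{\|z\|<10\}$ and is in the target ball at time $1$ with probability at least $M^{-C}$.

*Case B: there is no such particle.* Then every particle is within $C\omega$ of $\Gamma$. We claim that each dies within time $\omega^2$ with probability at least $c\omega^2$, for large $n$.

This is clear for a particle within a large constant multiple of $\omega$ from $\partial\mathcal C$. For any other particle, there is a ball of radius $\omega$ at distance $O(\omega)$ on which $V\ge c$. Lemma 7(b) and compactness then give the claim.

Let the particle in $E_{\rm good}$ be the leader, and let $w$ be its position. Require all the others to die within time $\omega^2$ and land on the leader. Require the leader and each copy to stay within $\varepsilon\omega/8$ of their starting points for time $\omega^2$. This has probability at least $M^{-C}$. The probability that an initial particle leaves $\{\|z\|<10\}$ in this time is exponentially smaller.

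Now start the *soft* system from a gathered configuration. By the chain estimate, with probability at least $M^{-C}e^{-C\Lambda}$ the particles move inside $\mathcal C$, in time $O(\Lambda/M^2)$, to a configuration allowed in Proposition 6. Along the way $V\le CM^2$, so requiring that nobody dies costs another factor $e^{-C\Lambda}$.

Proposition 6 now gives the desired descent for the soft system with probability at least $e^{-C\Lambda}$. The gathered configurations form a compact subset of $(\mathcal C\setminus\operatorname{supp}V)^N$. Lemma 7(a) therefore transfers this bound to $D_n$, uniformly over these configurations, for large $n$. ∎

The next lemma uses the comparison of hitting probabilities with lifetimes from [BBF, §6].

**Lemma 10.** Fix $M$, $n$ and $0<a<b$. The minimum of $\tau_\infty$ and the exit time of $\|X\|$ from $(a,b)$ has expectation bounded uniformly in the initial configuration.

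*Proof.* In $\Omega=D_n\cap\{\|z\|<2b\}$, let $h(z)$ be the probability of exiting through $\{\|z\|=2b\}$. Let $u(z)$ be the expected time spent in $\{\|z\|>a\}$ before exiting.

The boundary of $D_n$ is smooth away from $0$. Hopf's lemma and an exterior ball barrier give a constant $A$ such that $u\le Ah$ on $\{a\le\|z\|\le b\}$. The strong Markov property extends this inequality to $\{\|z\|\le a\}$.

Up to the time in question, $\sum_i(Ah-u)(X^i)$ lies in $[0,AN]$, has nonnegative jumps, and has drift at least $1$. The expectation is therefore at most $AN$. ∎

## 7. Proof of Theorem 2

Let $k_*=\lfloor\sqrt T/\log\lambda\rfloor-1$ and $q=\frac12e^{-C\Lambda}$, with $C$ from Lemma 9. Fix $M$ so large that $qk_*>1$. Then fix $n\ge n_0(M)$.

Divide the evolution in $D_n$ into stages. A stage at level $k$ starts with $\|X\|\le\lambda^k/2$. It ends in one of three ways.

- $\|X\|$ reaches $\lambda^{k+1}/2$. The next level is $k+1$.
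- $\|X\|\le\lambda^{k-k_*}/2$. The next level is $k-k_*$.
- Extinction occurs. We then let this and all later level increments equal $-k_*$, and give the later stages duration zero.

By Lemma 10 and scaling, a stage at level $k$ has conditional expected duration at most $C'\lambda^{2k}$, where $C'$ may depend on $M$ and $n$. By Lemmas 8 and 9 and scaling, it ends upward with conditional probability at most $1-q$.

The successive levels $k_j$ thus have bounded increments with conditional mean at most $1-qk_*<0$. So $k_j\to-\infty$ at a linear rate, and the total duration of all stages is almost surely finite.

Either extinction occurs during some stage, or $\|X\|$ tends to zero along a bounded sequence of times. The latter is impossible on a compact subinterval of $[0,\tau_\infty)$. Hence $\tau_\infty<\infty$ almost surely in $D_n$.

Moreover, $e^{\gamma k_j}$ is a supermartingale for some small $\gamma>0$. So from any start with $\|X_0\|\le1/2$, with probability at least $1-e^{-\gamma}$, extinction occurs before $\|X\|$ reaches $\lambda/2$.

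Cut off and round $D_n$ far from the origin. This gives a bounded domain $D\subset D_n$ that agrees with $D_n$ on $\{\|z\|<\lambda\}$ and has smooth boundary away from $0$. It is a Lipschitz domain, and the last estimate holds in $D$.

Fix a closed ball in $D\cap\{\|z\|<1/2\}$. Repeat the proof of Lemma 10, with $a=1/2$ and with $h$ the probability of hitting this ball before $\partial D$. From any configuration, almost surely in finite time, either extinction occurs, or $\|X\|\le1/2$, or a particle hits the ball.

In the last case, with probability bounded below, all the other particles die within unit time and land on that particle, while it and its copies stay in $D\cap\{\|z\|<1/2\}$. Consequently
$$\inf_{\mathbf z\in D^N}\mathbb P_{\mathbf z}(\tau_\infty<\infty)>0.$$
By the Markov property and Lévy's zero–one law, this probability equals $1$ for every $\mathbf z\in D^N$. ∎
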